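\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}
\newcommand{\bG}{\mathbf G}\newcommand{\bL}{\mathbf L}\newcommand{\bM}{\mathbf M}
\newcommand{\bS}{\mathbf S}\newcommand{\bT}{\mathbf T}\newcommand{\bB}{\mathbf B}
\newcommand{\bU}{\mathbf U}\newcommand{\bP}{\mathbf P}\newcommand{\bC}{\mathbf C}
\newcommand{\bH}{\mathbf H}\newcommand{\bW}{\mathbf W}\newcommand{\bY}{\mathbf Y}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}\newcommand{\cF}{\mathcal F}
\newcommand{\sH}{\mathsf H}\newcommand{\sR}{\mathsf R}\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\bl}{bl}
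\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\str}{str}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\df}{df}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\let\eps=\epsilon
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{On the inductive Alperin--McKay condition for the prime $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every finite non-abelian simple group satisfies the inductive Alperin--McKay condition for the prime $3$. As a consequence, the Alperin--McKay conjecture and Olsson's conjecture hold for all $3$-blocks of all finite groups.
\end{abstract}

\section{Introduction}

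At the 1975 Park City conference on finite groups, J. L. Alperin proposed a version of McKay's conjecture for blocks, known today as the \emph{Alperin--McKay conjecture}. Let $G$ be a finite group, $\ell$ a prime and $B$ an $\ell$-block of $G$ with defect group $D$. A character $\chi\in\Irr(B)$ has \emph{height zero} if $\chi(1)_\ell=|G:D|_\ell$. We write $\Irr_0(B)$ for the set of these characters.

\begin{conj}[Alperin, \cite{Al76}]\label{AM}
If $B'$ is the Brauer correspondent of $B$ in $N_G(D)$, then
$$|\Irr_0(B)|=|\Irr_0(B')|.$$
\end{conj}

Two neighbouring conjectures have been settled recently. Cabanes and Sp\"ath \cite{CS26} completed the proof of McKay's conjecture. Alperin's weight conjecture, whose inductive condition was studied for classical groups by Feng, Li and Zhang \cite{FLZ19}, has been proved in its numerical blockwise form in \cite{OAI26}.

Sp\"ath \cite{Sp13} reduced Conjecture \ref{AM} to the \emph{inductive Alperin--McKay} (iAM) condition on simple groups, and Ruhstorfer \cite{Ru25} used this reduction to prove the conjecture for $\ell=2$. For odd primes the condition is known for the alternating groups \cite{Sp13}, the sporadic groups \cite{Br} and the Suzuki and Ree groups \cite{Ma14}. For the other groups of Lie type in non-defining characteristic there are results for particular types and families of blocks, mostly with $\ell\ge5$; see for instance \cite{BS20}, \cite{CSS21} and \cite{Ru22b}. The prime $3$ has difficulties of its own. It is bad for every exceptional type, it may divide the order of the centre in types $A$ and $E_6$, and the normalizer of a defect group need not normalize the expected Levi subgroup.

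In this paper we treat this prime completely.

\begin{thm}\label{main}
Every finite non-abelian simple group satisfies the (iAM) condition (cf.\ Definition \ref{iAM}) for the prime $3$.
\end{thm}

\begin{thm}\label{main2}
The Alperin--McKay conjecture \ref{AM} holds for every $3$-block of every finite group.
\end{thm}

We obtain in fact the stronger form with character triples stated in Theorem \ref{NS}. Another consequence is Olsson's conjecture for the prime $3$.

\begin{cor}\label{olsson}
If $B$ is a $3$-block of a finite group with defect group $D$, then $|\Irr_0(B)|\le|D:[D,D]|$.
\end{cor}

Let $G=\bG^F$ be a finite reductive group over $\mathbb F_q$ with $3\nmid q$, and let $d\in\{1,2\}$ be the order of $q$ modulo $3$. In the language of \cite{FLZ19}, the prime $3$ is linear or unitary according to the value of $d$. We handle both cases, and all types, by one construction. For a $d$-split Levi subgroup $\bL$, a braid group acts on the cohomology of a Deligne--Lusztig variety, compatibly with all automorphisms of $G$. On the cuspidal part we deform this action to one of $N_G(\bL)$. The deformation preserves defects and Clifford theory, and a count of fixed points modulo $3$ shows that it respects blocks (Theorem \ref{key}). No extension of a local character has to be computed.

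For $d=1$ the construction builds on Howlett--Lehrer theory \cite{HL80}, of which an equivariant version was given by Malle and Sp\"ath \cite{MS16}. For $d=2$ the braid operators are those of Brou\'e--Michel \cite{BM97} and Digne--Michel \cite{DM14}. We need a case of the conjectures of these authors on disjointness of cohomology groups. This problem was studied in \cite{DMR07} and recently by Eteve \cite{Et26}; we give a direct proof of the statement that we use (Proposition \ref{mackey}).

Besides the classification of finite simple groups and the results mentioned above, which include Breuer's computations \cite{Br}, we rely on Ruhstorfer's reduction to quasi-isolated blocks \cite{Ru22a} and on the description of these blocks by Enguehard \cite{En00} and Kessar--Malle \cite{KM13,KM15}. The preprint \cite{OAI26} is used only for seven individual simple groups, through Proposition \ref{small}(ii).

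The plan of the paper is as follows. Section \S\ref{prelim} contains the notation and the results that we quote. In \S\ref{DL} we study the cohomology of Deligne--Lusztig varieties, and in \S\ref{corr} we construct the character correspondence. It is applied to quasi-isolated blocks in \S\ref{qi}. The main theorems are proved in \S\ref{end}.

\section{Preliminaries}\label{prelim}

\subsection{General results}

Let $K=\overline{\mathbb Q}_3$, with valuation ring $\cO$ and maximal ideal $\mathfrak m$. Unless a modulus is given, $\equiv$ means congruence modulo $\mathfrak m$. All blocks are $3$-blocks, and we identify them with their idempotents over $\cO$. Our reference for block theory is \cite{Na98}. For a finite group $X$ and $\chi\in\Irr(X)$ we put $\df(\chi)=(|X|/\chi(1))_3$. Stabilizers are indicated by subscripts.

Let $(A,X,\chi)$ be a character triple and $\cP$ an associated projective representation of $A$. The values of factor sets are always taken to be roots of unity. We call $u\in\cO A$ \emph{homogeneous} if it commutes with $X$ and is supported on one coset of $X$. Then $\cP(u)$ is a scalar $\omega_\cP(u)\in\cO$. For $H\le A$, let $u_H$ be the part of $u$ supported on $H$. If $Q\le X$ is a normal $3$-subgroup of $A$, then as usual
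\begin{equation}\label{trunc}
\omega_\cP(u)\equiv\omega_\cP(u_{C_A(Q)}).
\end{equation}

Let $(H,M,\psi)$ be a character triple with $A=XH$, $M=X\cap H$ and $C_A(X)\le H$. We write $(A,X,\chi)\ge_c(H,M,\psi)$ if there are associated projective representations $\cP$ and $\cP'$ whose factor sets agree on $H$ and which give the same scalars on $C_A(X)$. We write $(A,X,\chi)\ge_b(H,M,\psi)$ if moreover $C_A(D)\le H$ for a defect group $D$ of $\bl(\psi)$, and $\cP,\cP'$ can be chosen such that
\begin{equation}\label{B}
\omega_\cP(u)\equiv\omega_{\cP'}(u_H)\quad\text{for all homogeneous }u\in\cO A.
\end{equation}
The usual definition \cite{NS14,Sp18} requires instead that $\bl(\eta)=\bl(\eta')^J$ whenever $X\le J\le A$ and $\eta\in\Irr(J)$, $\eta'\in\Irr(J\cap H)$ are afforded by $\cP\otimes\mathcal S$, $\cP'\otimes\mathcal S$ for a projective representation $\mathcal S$ of $J/X$. This follows from \eqref{B} by splitting the class sums of $J$ into homogeneous parts. The case where $J/X$ is cyclic gives the converse.

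\begin{lem}\label{cancel}
Let $\mathcal T_i=(A_i,X_i,\chi_i)$, $0\le i\le2$, be character triples with $A_0\le A_1\le A_2$ and $X_i=X_2\cap A_i$. Assume that the blocks $\bl(\chi_i)$ have a common defect group and that $\mathcal T_1\ge_b\mathcal T_0$. Then $\mathcal T_2\ge_b\mathcal T_1$ if and only if $\mathcal T_2\ge_b\mathcal T_0$.
\end{lem}

\begin{proof}
Two projective representations associated with the same triple differ, up to similarity, by a scalar function on the common quotient $A_i/X_i$. So the two given relations can be realized by three projective representations $\cP_0,\cP_1,\cP_2$. The conditions for the third relation follow, since $(u_{A_1})_{A_0}=u_{A_0}$.
\end{proof}

\subsection{The inductive Alperin--McKay condition}

We use the condition of \cite{Sp13} in the formulation of \cite[\S4]{Sp18}, with the normalizer of a defect group as the local subgroup.

\begin{defn}\label{iAM}
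Let $X$ be quasi-simple, $A=X\rtimes\Aut(X)$, and $b$ a block of $X$ with defect group $D$ and Brauer correspondent $b'$. We call $b$ \emph{AM-good} if there is an $N_A(D)_b$-equivariant bijection $\Omega:\Irr_0(b)\to\Irr_0(b')$ such that
$$(A_\chi,X,\chi)\ge_b(N_A(D)_\chi,N_X(D),\Omega(\chi))\quad\text{for all }\chi\in\Irr_0(b).$$
A simple group \emph{satisfies the (iAM) condition} if all blocks of its universal covering group are AM-good.
\end{defn}

Blocks of central defect are trivially AM-good.

\begin{thm}[{\cite[Thm.~C]{Sp13}, \cite[Thm.~7.1]{NS14}}]\label{NS}
Let $X\unlhd A$ be finite groups such that all non-abelian simple groups involved in $X$ satisfy the (iAM) condition. Then a bijection as in Definition \ref{iAM} exists for every block $b$ of $X$.
\end{thm}

The next two results will dispose of some special groups. Arguments of this kind are well known for cyclic outer automorphism groups; cf.\ \cite[\S8]{Sp13}.

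\begin{lem}\label{twist}
In Definition \ref{iAM}, suppose that $\Omega$ exists with $\ge_c$ in place of $\ge_b$. If $\Out(X)_b$ is abelian or $C_{\Aut(X)}(D)$ is a $3$-group, then $b$ is AM-good.
\end{lem}

\begin{proof}
Let $\omega(u)$ and $\omega'(u)$ be the reductions modulo $\mathfrak m$ of the two sides of \eqref{B}. By \eqref{trunc}, $\omega'$ factors through the Brauer homomorphism. So $\omega$ and $\omega'$ are multiplicative up to the same factor set, and they agree on $Z(\cO X)$. Let $u,v$ be homogeneous and supported on a coset of order $m$. Then $\omega(v)\omega(u)^{m-1}=\omega'(v)\omega'(u)^{m-1}$. Hence $\omega$ and $\omega'$ are non-zero on the same cosets. These form a subgroup $A_0/X$, on which $\omega=\xi\omega'$ for a linear character $\xi$ of $3'$-order.

We have $A_0\le XC_A(D)$, and $\xi$ is trivial on $C_A(X)$. So $\xi=1$ if $C_{\Aut(X)}(D)$ is a $3$-group. If $\Out(X)_b$ is abelian, we extend $\xi$ to $A_\chi/XC_A(X)$ and multiply $\cP'$ by this extension.
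\end{proof}

\begin{prop}\label{small}
Keep the notation of Definition \ref{iAM} and put $Z_0=Z(X)_3$. Then $b$ is AM-good in each of the following cases.
\begin{enumerate}[(i)]
\item $D$ is a Sylow $3$-subgroup, $C_X(D)=Z(D)Z(X)$, and either $\Out(X)_b$ is abelian or $C_{\Aut(X)}(D)$ is a $3$-group.
\item $|Z_0|\le3$, $D/Z_0$ is abelian, and $\Out(X)_b$ is trivial or generated by an involution inverting $Z_0$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) By \cite[Thm.~B]{CS26} there is an $N_A(D)$-equivariant bijection between the irreducible characters of $3'$-degree of $X$ and of $N_X(D)$ which satisfies $\ge_c$. It respects blocks, since blocks of maximal defect are here determined by the character of $Z(X)_{3'}$ that they cover. Now apply Lemma \ref{twist}.

(ii) The blockwise Alperin weight conjecture holds for all finite groups \cite{OAI26}. By \cite{KR89}, a block with abelian defect groups therefore has as many irreducible characters as its Brauer correspondent. All of them have height zero \cite{KM13}. Let $\gamma$ be a $2$-element of $\Aut(X)_{D,b}$ generating $\Out(X)_b$. We apply the equality to $X/Z_0$ and, using the Harris--Kn\"orr correspondence, to the covering blocks of $(X/Z_0)\rtimes\langle\gamma\rangle$. By Clifford theory this yields a $\gamma$-equivariant bijection between the characters of $b$ and of $b'$ that are trivial on $Z_0$.

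If $D$ is non-abelian, then $Z_0=[D,D]$ and these are exactly the characters of height zero. If $D$ is abelian and $Z_0\ne1$, we also apply the equality to $X$. On either side the two faithful characters of $Z_0$ lie under equally many characters, by Galois conjugation, and they are interchanged by $\gamma$ if $\gamma$ is outer. So in all cases there is an equivariant bijection $\Irr_0(b)\to\Irr_0(b')$ preserving central characters. As $\Out(X)_b$ is cyclic, it satisfies $\ge_c$ (cf.\ \cite[\S2]{Sp18}), and Lemma \ref{twist} applies.
\end{proof}

\subsection{Background on finite groups of Lie type}\label{lie}

Let $\bG$ be a connected reductive group with a Frobenius endomorphism $F$ over $\mathbb F_q$, where $q\equiv\eps\pmod 3$ and $\eps=\pm1$. Let $d$ be the order of $\eps$. We write $G=\bG^F$, $L=\bL^F$ and so on, and refer to \cite{DM20} for Deligne--Lusztig theory. By a \emph{split Levi subgroup} we mean a $d$-split one. This is the centralizer $\bL$ of a torus on which $F$ acts by $x\mapsto x^{\eps q}$. Let $\bS=\bS_\bL$ be the largest such torus in $Z(\bL)$, and put
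$$N=N_G(\bL),\qquad W=N/L.$$
The $3$-torsion subgroup $\bS[3]$ lies in $Z(L)$. The finite group $W$ acts faithfully on the cocharacter lattice $X_*(\bS)$. By Minkowski's lemma,
\begin{equation}\label{mink}
W\text{ acts faithfully on }\bS[3].
\end{equation}

The group $\bL$ is a standard Levi subgroup for some pair $\bT\le\bB$ consisting of an $F$-stable maximal torus and a Borel subgroup, with $F(\bB)=\bB$ if $\eps=1$ and $F(\bB)$ opposite to $\bB$ if $\eps=-1$. All such pairs are $G$-conjugate. On $X_*(\bT)$ we have $F=\eps q\varphi$, where $\varphi$ has finite order and permutes the simple coroots.

Now let $\bG$ be simple and simply connected with $G$ quasi-simple, and let $\bG^*$ be its dual. Each block $b$ of $G$ lies in $\cE_3(G,s)$ for a semisimple $3'$-element $s\in\bG^{*F}$. It is \emph{strictly quasi-isolated} if $C^\circ_{\bG^*}(s)C_{\bG^*}(s)^F$ lies in no proper Levi subgroup of $\bG^*$.

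\begin{thm}[Ruhstorfer \cite{Ru22a}]\label{Ru}
Assume that all non-abelian simple groups of order less than $|G/Z(G)|$ satisfy the (iAM) condition, and that all strictly quasi-isolated blocks of $G$ are AM-good. Then every block of $G$ is AM-good.
\end{thm}

This is the main theorem of \cite{Ru22a} in its form for a minimal counterexample, as in \cite{Ru25}: its proof uses the hypothesis only for $G$ and for components of proper Levi subgroups. The assumption made there on stabilizers and extensions of characters is now known in all types, the last case being \cite{Sp25}.

\begin{thm}[{Kessar--Malle \cite[Thm.~A]{KM15}}]\label{KM}
For each block $b$ in $\cE_3(G,s)$ there are, after conjugating $s$, a split Levi subgroup $\bL$ and $\lambda\in\cE(L,s)$ with the following properties, where $\bC=C^\circ_{\bL^*}(s)$.
\begin{enumerate}[(i)]
\item All constituents of $R_\bL^\bG(\lambda)$ lie in $b$.
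\item $Z^\circ(\bC)$ and $Z^\circ(\bL^*)$ have the same Sylow $d$-torus.
\item The unipotent characters of $\bC^F$ attached to $\lambda$ by Jordan decomposition are $d$-cuspidal, and their restrictions to $[\bC,\bC]^F$ have central defect.
\end{enumerate}
\end{thm}

\section{Deligne--Lusztig varieties of split Levi subgroups}\label{DL}

In this section $\bG$ is any connected reductive group and $\bL$ is a split Levi subgroup.

\subsection{The braid operators}

The roots which are non-trivial on $\bS$ define a hyperplane arrangement in $\mathfrak a=X_*(\bS)\otimes\mathbb R$. Each chamber $c$ gives a parabolic subgroup $\bL\bU_c$, and $F(\bU_c)=\bU_{\eps c}$. Put
$$\bY_c=G/\bU_c^F\quad\text{if }\eps=1,\qquad \bY_c=\{g\in\bG\mid g^{-1}F(g)\in\bU_c\}\quad\text{if }\eps=-1.$$
The group $G\times L$ acts by $(x,l)g=xgl^{-1}$, and $R\Gamma_c(\bY_c,\Z_3)$ is perfect over $\Z_3G$. Let $\sH(c)=\bigoplus_iH^i_c(\bY_c,K)$. We write $\str$ for alternating traces.

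\begin{lem}\label{theta}
There are isomorphisms $\theta_{c',c}:\sH(c)\to\sH(c')$ of graded $G\times L$-modules, induced by isomorphisms of the integral complexes, such that $\theta_{c'',c'}\theta_{c',c}=\theta_{c'',c}$ whenever $c'$ lies on a minimal gallery from $c$ to $c''$.
\end{lem}

\begin{proof}
If $\eps=1$, then $\sH(c)=KGe_c$, where $e_c$ is the averaging idempotent of $\bU_c^F$. Let $\theta_{c',c}$ be right multiplication by $e_{c'}$. It is invertible over $\Z_3$ by \cite{HL94}.

Let $\eps=-1$. For $g\in\bY_c$ write $g^{-1}F(g)=uv$ with $u\in\bU_c\cap\bU_{-c'}$ and $v\in\bU_c\cap\bU_{c'}$. Then $(gu)^{-1}F(gu)=vF(u)\in\bU_{c'}$. So $g\mapsto gu$ is an equivariant morphism $\bY_c\to\bY_{c'}$, and we let $\theta_{c,c'}$ be the pull-back along it.

In both cases the relation follows from $\bU_{c'}=(\bU_{c'}\cap\bU_c)(\bU_{c'}\cap\bU_{c''})$. For $\eps=-1$ the morphism $\bY_c\to\bY_{-c}$ is $F$, and it factors through every $\bY_{c'}$. Hence all these morphisms induce isomorphisms.
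\end{proof}

By \cite{Sa87}, these relations present the fundamental groupoid of the complement of the complexified arrangement. So each path $\gamma$ in this groupoid gives an operator $\theta_\gamma$. Fix a chamber $c$, put $\sH=\sH(c)$, and let $\Pi$ be the fundamental group at $c$. Let $\cB$ be the group of pairs $(\gamma,n)$, where $n\in N$ and $\gamma$ is a path from $nc$ to $c$. It is an extension
$$1\to\Pi\to\cB\to N\to1$$
and contains $\Pi\times L$ as a normal subgroup. We let $(\gamma,n)$ act on $\sH$ as right translation by $n^{-1}$ followed by $\theta_\gamma$. This action commutes with $G$.

For a $KG$-module $V$ and a $KL$-module $V'$ put
$${}^*\sR_\bL^\bG V=(\sH\otimes V)^G,\qquad \sR_\bL^\bG V'=\Hom_L(\sH,V').$$
These adjoint functors are Lusztig restriction and induction taken \emph{without signs}. They do not depend on $c$. They are transitive, since for a split Levi subgroup $\bM\ge\bL$ and compatible chambers, multiplication gives
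\begin{equation}\label{trans}
\bY_\bM^\bG\times_M\bY_\bL^\bM\cong\bY_\bL^\bG.
\end{equation}
We call $\mu\in\Irr(L)$ \emph{cuspidal} if ${}^*\sR^\bL_{\bL'}\mu=0$ for all proper split Levi subgroups $\bL'$ of $\bL$.

\subsection{A trace map}

For $\phi\in K\cB$ define
$$\tau(\phi)=\frac1{|G|}\sum_{l\in L}\str(\phi l^{-1}\mid\sH)\,l\ \in KL.$$

\begin{lem}\label{trace}
\begin{enumerate}[(i)]
\item $\tau$ is a map of $(L,L)$-bimodules, $\tau(\cB)\subseteq\cO L$, and $\tau(1)=(\eps q)^{-\dim\bU_c}$.
\item If $\phi\in\cB$ has non-trivial image in $W$, then $\tau(\phi)\in(1+y+y^2)\cO L$ for some $1\ne y\in\bS[3]$.
\item If $\phi_w\in\cB$ lifts $w\in W$, then $\bigoplus_{w}\phi_wKL$ embeds in $\End_G(\sH)$.
\end{enumerate}
\end{lem}

\begin{proof}
The bimodule property is formal. The trace of an endomorphism of a perfect complex of $\Z_3G$-modules is divisible by $|G|$ in $\Z_3$. The central element $\tau(1)$ acts on $\mu\in\Irr(L)$ by $|L|R_\bL^\bG\mu(1)/(|G|\mu(1))$, so the degree formula for $R_\bL^\bG$ completes (i).

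Let $w\neq1$ be the image of $\phi$. By \eqref{mink} there is $z\in\bS[3]$ with $y={}^wz\,z^{-1}\ne1$. From $\phi z={}^wz\,\phi$ we get $y\tau(\phi)=\tau(\phi)$, whence (ii). As $1+y+y^2$ lies in the radical of $\cO L$, the matrix $(\tau(\phi_v^{-1}\phi_w))_{v,w}$ is invertible over $\cO L$. This gives (iii).
\end{proof}

\subsection{The endomorphism algebra}

\begin{prop}\label{mackey}
Let $\bL,\bM$ be split Levi subgroups of the same semisimple rank, let $\mu\in\Irr(L)$ be cuspidal and let $\nu\in\Irr(M)$. Then
$$\langle\sR_\bL^\bG\mu,\sR_\bM^\bG\nu\rangle=\sum_g\langle\mu,{}^g\nu\rangle,$$
where $g$ runs over $L\backslash\{g\in G\mid{}^g\bM=\bL\}$.
\end{prop}

\begin{proof}
For $\eps=1$ this follows from the Mackey formula for Harish-Chandra induction. Let $\eps=-1$. Lemma \ref{trace}(iii) gives the inequality $\ge$. We may assume that $\bL$ and $\bM$ are standard for a pair $\bT\le\bB$ as in \S\ref{lie}, with sets $I$ and $J$ of simple roots. Let $\bW$ be the Weyl group, $\bB^-=F(\bB)$, $\bP=\bL\bU\ge\bB$ and $\bU^-=F(\bU)$. Note that $F$ acts on $\bW$ as a Coxeter automorphism stabilizing $\bW_I$ and $\bW_J$.

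\emph{Step 1.} We use complexes of $K$-sheaves on $\bG$ which are equivariant on the left and on the right under Borel subgroups, against Kummer local systems on $\bT$, together with their convolution $*$ \cite[\S3]{LY20}. Shifts and Kummer systems are left out of the notation. For $x\in\bW$, let $\Delta_x$ and $\Delta^-_x$ be the $!$-extensions of the equivariant rank one local systems on $\bB x\bB$ and $\bB^-x\bB^-$. Let $\nabla^x$ be the $*$-extension from $\bB x\bB^-$. Both $!$- and $*$-extensions from Bruhat cells multiply when lengths add, and $\Delta_x$ is inverse to the $*$-extension from $\bB x^{-1}\bB$. Translating by the longest element, we obtain
\begin{equation}\label{w0}
\Delta_x*\nabla^1\cong\nabla^x\cong\nabla^1*\Delta_x^-.
\end{equation}

Suppose that $\cF$ is $(\bB,\bB^-)$-equivariant and that its two Kummer systems correspond under $F$. Then its pull-back by $g\mapsto g^{-1}F(g)$ descends to $\bG/\bB$. Let $[\cF]_\bG$ be the total cohomology of the descended complex, a $KG$-module. Since the Lang map is \'etale, $[\nabla^v]_\bG$ is the ordinary cohomology of a Deligne--Lusztig variety with coefficients given by a character of a finite torus. Transitivity and Poincar\'e duality give
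\begin{equation}\label{ind}
[\nabla^v]_\bG\cong\sR_\bM^\bG[\nabla^v]_\bM\qquad(v\in\bW_J).
\end{equation}
Every $\nu$ occurs in some $[\nabla^v]_\bM$ by \cite[Cor.~7.7]{DL76}. Since $\ge$ is known for all $\nu$, it suffices to prove $\le$ with $[\nabla^v]_\bM$ in place of $\nu$.

\emph{Step 2.} Take $c$ with $\bU_c=\bU^-$. The quotient of $\bY_c\times\bG/\bB$ by $G$ is $\bU^-\times\bG/\bB$. So ${}^*\sR_\bL^\bG[\nabla^v]_\bG$ is the compactly supported cohomology of the complex
$$(u,g\bB)\mapsto\nabla^v(g^{-1}uF(g)).$$
We filter by the orbits $\bP x\bB/\bB$, with $x$ minimal in $\bW_Ix$. Such an orbit maps to $\bL/(\bL\cap\bB)$, with fibre $l\bB x\bB/\bB$ over $l$. For $g=lg_1$ we have
$$g^{-1}uF(g)=g_1^{-1}\cdot l^{-1}F(l)\cdot u'F(g_1),\qquad u'=F(l)^{-1}uF(l).$$
The map $(u',g_1)\mapsto(g_1,u'F(g_1))$ to $\bB x\bB/\bB\times\bB^-F(x)\bB^-/\bB^-$ is a fibration in affine spaces, because $\bU^-$ is transitive on the second factor. Hence the orbit contributes $[\cF_x|_\bL]_\bL$, where by \eqref{w0}
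$$\cF_x=\Delta_x*\nabla^v*\Delta^-_{F(x)^{-1}}\cong\mathcal A_x*\nabla^1,\qquad\mathcal A_x=\Delta_x*\Delta_v*\Delta_{F(x)^{-1}}.$$
The complex $\mathcal A_x$ is an iterated extension of shifts of the $\Delta_y$, each taken $m_{x,y}$ times, where $m_{x,y}$ is the total dimension of its stalk at $y$. So $\cF_x$ is an iterated extension of shifts of the $\nabla^y$ with the same multiplicities. On the open set $\bU\bL\bU^-$ the complex $\nabla^y$ vanishes unless $y\in\bW_I$, and in that case it is the pull-back of the corresponding complex on $\bL$. Therefore
\begin{equation}\label{bound}
\langle\mu,{}^*\sR_\bL^\bG[\nabla^v]_\bG\rangle\le\sum_x\sum_{y\in\bW_I}m_{x,y}\langle\mu,[\nabla^y]_\bL\rangle.
\end{equation}

\emph{Step 3.} Suppose that $m_{x,y}\ne0$ with $y\in\bW_I$. Then $\bB y\bB F(x)\bB=\bB yF(x)\bB$ meets $\bB x\bB v\bB$, so $yF(x)\in x\bW_J$. Write $x=zx'$ with $z$ minimal in $\bW_Ix\bW_J$ and $x'\in\bW_J$. We get $F(z)=z$ and $y\in\bW_I\cap z\bW_Jz^{-1}=\bW_{I\cap zJ}$. The set $I\cap zJ$ defines a split Levi subgroup of $\bL$. If it is proper, then $\langle\mu,[\nabla^y]_\bL\rangle=0$ by cuspidality and \eqref{ind} applied in $\bL$.

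Otherwise $zJ=I$ and $x=z$, so that $\mathcal A_z\cong\Delta_{zvz^{-1}}*\Delta_z*\Delta_{z^{-1}}$. For $y\in\bW_I$, the affine space $\bB z\bB/\bB$ meets its translate by $y$ only if $y=1$. Thus $\Delta_z*\Delta_{z^{-1}}$ restricts to $\Delta_1$ on $\bP$, and $m_{z,y}$ is $1$ for $y=zvz^{-1}$ and $0$ for all other $y\in\bW_I$. Choose a representative $\dot z\in G$. It conjugates $(\bM,\bM\cap\bB)$ to $(\bL,\bL\cap\bB)$, so the corresponding term of \eqref{bound} is $\langle\mu,{}^{\dot z}[\nabla^v]_\bM\rangle$. Distinct $z$ give distinct cosets $L\dot z$, which completes the proof.
\end{proof}

Let $e\in KL$ be the sum of the central idempotents $e_\mu$ of the cuspidal characters $\mu$. For $\chi\in\Irr(G)$ afforded by $V_\chi$, put $M_\chi={}^*\sR_\bL^\bG V_\chi$. This is a graded $K\cB$-module. Let $\cE_\bL$ be the set of those $\chi$ with $eM_\chi\ne0$.

\begin{cor}\label{end-alg}
The map $K\cB e\to\End_G(e\sH)$ is surjective, and $\dim\End_G(e\sH)=\dim KNe$. For $\chi\in\cE_\bL$ we have $M_\chi=eM_\chi$, and $M_\chi$ lies in a single degree. These modules are the simple $\End_G(e\sH)$-modules.
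\end{cor}

\begin{proof}
Proposition \ref{mackey} gives the dimension and shows that $M_\chi=eM_\chi$. Surjectivity then follows from Lemma \ref{trace}(iii). So $M_\chi$ is simple over $K\cB$, and $\cB$ preserves the grading.
\end{proof}

\section{A character correspondence}\label{corr}

\subsection{The deformation}

Let $\mu$ be cuspidal. By Clifford theory, the centralizer of $L$ in $K\cB_\mu e_\mu$ is a twisted group algebra $K_\alpha[\cB_\mu/L]$. Here $\alpha$ is inflated from $W_\mu$, and its values are roots of unity. The basis elements have the form $T=\phi j^{-1}$, where $\phi\in\cB_\mu$ and $j$ is a unit of finite order in $KLe_\mu$ inducing the same automorphism as $\phi$. Define a linear form $\tau_\mu$ on this algebra by $\tau(T)=\tau_\mu(T)\tau(1)e_\mu$. Then
\begin{equation}\label{taumu}
\tau_\mu(T)=\frac{\str(T\mid\sH)}{\str(e_\mu\mid\sH)},\qquad\text{and}\quad\tau_\mu(\phi j^{-1})\in3\cO\ \text{ if }\phi\notin\Pi L.
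\end{equation}
Indeed, in the latter case Lemma \ref{trace}(ii) gives $\tau(\phi j^{-1})=3xj^{-1}$ with $x\in\cO Le_\mu$, and a power of the scalar $xj^{-1}$ lies in $\cO Le_\mu$.

Let $c_1,c_2$ be adjacent chambers separated by a hyperplane $h$. Transporting the loop $c_1\to c_2\to c_1$ along any path from $c$ to $c_1$ gives a \emph{meridian} $\pi\in\Pi$ around $h$. Suppose that $W$ contains a reflection $r$ in $h$, represented by $n\in N$. Transporting $(c_2\to c_1,n)$ along the same path gives $\sigma\in\cB$ with $\sigma^2\in\pi L$.

\begin{lem}\label{quad}
On $e\sH$ there is a unique relation $\pi=a_h+b_\pi$ with $a_h\in1+3\Z_3$ and $b_\pi\in\sigma KLe$, where $b_\pi=0$ if $r$ does not exist. We have $b_\pi e_\mu=0$ unless $r$ fixes $\mu$. If it does, then $b_\pi e_\mu=\beta T$ with $\beta\in3\cO$, where $T\in\sigma KLe_\mu$ commutes with $L$ and $T^2=\pi e_\mu$.
\end{lem}

\begin{proof}
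Uniqueness follows from Lemma \ref{trace}(iii). Let $\bM$ be the centralizer of the subtorus of $\bS$ given by $h$. Under \eqref{trans}, the operators between $c_1$ and $c_2$ are induced by those of $\bM$. So we may assume that $\bG=\bM$. Put $m=\dim\bU_c$.

If $\eps=-1$, then $\pi$ is the pull-back by $F^2$, and $\sigma$ is the pull-back by $F$ composed with a translation. For $g\in\bY_c$ put $u=g^{-1}F(g)$. If $F^2(g)=gl$ with $l\in L$, then $uF(u)=l$, which forces $u=l=1$. Also $F(g)\notin g(N\setminus L)$. So the Lefschetz formula gives $\tau(\pi)=1$ and $\tau(\sigma)=0$. If $\eps=1$, then inspecting the coefficients of $e_ce_{-c}$ and $ne_c$ gives $\tau(\pi)=q^{-2m}$ and $\tau(\sigma)=0$.

By Corollary \ref{end-alg} we have $\pi e_\mu=ae_\mu+\beta T$ for scalars $a$ and $\beta$, where the second term is present only if $W_\mu\ne1$. Applying $\tau_\mu$ gives $a=\tau(\pi)/\tau(1)$, which is a power of $\eps q$. Multiplying by $T^{-1}$ first gives $0=a\tau_\mu(T^{-1})+\beta$. So $\beta\in3\cO$ by \eqref{taumu}.
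\end{proof}

Let $\cR_0$ be the integral closure of $\Z_3[[t]]$ in an algebraic closure of its field of fractions. It is a local domain containing $\cO$. Choose $\cO$-algebra homomorphisms $\cR_0\to\cO$ with $t\mapsto0$ and $t\mapsto3$. They are congruent modulo $\mathfrak m$. Let $\cR$ be the localization of $\cR_0$ at the complement of the union of their kernels. This is a semilocal $K$-algebra, integrally closed in an algebraically closed field. Hence $\cR^\times$ is divisible, every separable $\cR$-algebra which is free of finite rank is a product of matrix algebras, and the automorphisms of a matrix algebra over $\cR$ are inner.

Let $\cH$ be the quotient of $\cR\cB e$ by the relations
\begin{equation}\label{rel}
\pi=1+\tfrac t3\,(a_h-1+b_\pi)\qquad\text{for all meridians }\pi.
\end{equation}

\begin{thm}\label{deform}
The algebra $\cH$ is a product of matrix algebras over $\cR$. Its specializations at $t=0$ and $t=3$ are $KNe$ and $\End_G(e\sH)$. The resulting bijection
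$$\cE_\bL\to\Irr(KNe),\qquad\chi\mapsto\chi^\flat,$$
satisfies $\df(\chi)=\df(\chi^\flat)$, and the $L$-module $M_\chi$ affords the restriction of $\chi^\flat$.
\end{thm}

\begin{proof}
The part of $\cH$ over the $N$-orbit of $\mu$ is a matrix algebra over the corresponding quotient $\cH_\mu$ of $\cR_\alpha[\cB_\mu/L]$. We describe $\cH_\mu$ in the manner of \cite{HL80}.

In Lemma \ref{quad}, $T$ is determined up to sign, and $\beta^2$ depends only on the $W_\mu$-class of $r$. Fix $\beta=\beta_r$ for each class. If $\beta_r\ne0$, this determines $T$ and its image $\kappa_r\in K_\alpha W_\mu$. We have $\kappa_r^2=1$. By uniqueness of the relations, the $\kappa_r$ are permuted under conjugation by $W_\mu$. Thus the reflections $r$ with $\beta_r\ne0$ are the reflections of a normal reflection subgroup $W_0$ of $W_\mu$, and $r\mapsto\kappa_r$ extends to a $W_\mu$-equivariant splitting of $\alpha$ over $W_0$. The group $W_0$ is a Weyl group, and $W_\mu=W_0\rtimes W_1$ with $W_1$ the stabilizer of a chamber of $W_0$.

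Let $\rho_h\in1+t\Z_3[[t]]$ be the square root of $1+\frac t3(a_h-1)$. Assigning $\rho_h$ to each crossing of $h$ defines a character of $\cB_\mu/L$. After twisting by it, the relations \eqref{rel} read $\pi=1$ for the hyperplanes not belonging to $W_0$, and
$$T^2=1+\tfrac t3\beta_r\rho_h^{-1}T=1+(v_r-v_r^{-1})T,\qquad v_r\in1+t\cR_0,$$
for the others. The quotient of $\cB_\mu/L$ by the meridians of the first kind is the semidirect product of the braid group of $W_0$ with $W_1$. Therefore
\begin{equation}\label{HL}
\cH_\mu\cong\cH(W_0,(v_r))\rtimes_\alpha W_1,
\end{equation}
where the first factor is an Iwahori--Hecke algebra. In particular $\cH_\mu$ has a basis $(T_w)_{w\in W_\mu}$ with structure constants in $\cR_0$.

Let $\tau_0$ be the symmetrizing form with $\tau_0(T_w)=\delta_{w,1}$. The generic Schur elements of a Weyl group are products of a rational number, a monomial in the $v_r$, and cyclotomic polynomials $\Phi_k$, $k>1$, evaluated at such monomials \cite[Ch.~10, 11]{GP00}. For $x\in1+3\cO$ and $k>1$, the numbers $\Phi_k(x)$ and $\Phi_k(1)$ have the same valuation, since $1-\zeta$ has valuation less than that of $3$ for every root of unity $\zeta\ne1$. So both specializations of \eqref{HL} are semisimple, and $\cH$ is a product of matrix algebras. By Clifford theory, each Schur element of $\cH_\mu$ is a rational multiple of one of $\cH(W_0,(v_r))$. Hence its values $s_0$ and $s_3$ at $t=0$ and $t=3$ have the same valuation.

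The specialization of $\cH$ at $0$ is clearly $KNe$. The one at $3$ maps onto $\End_G(e\sH)$, and the map is bijective by Corollary \ref{end-alg}. This defines $\flat$. The assertion on $L$ holds because $KLe$ is a constant semisimple subalgebra.

It remains to compare degrees. At $t=3$ the $T_w$ span an $\cO$-order, on which $\tau_\mu\equiv\tau_0$ by \eqref{taumu}. So $\tau_\mu=\tau_0(z\,\cdot)$ for a central unit $z$ of this order. Expanding both forms in irreducible characters, we see that $\chi(1)/R_\bL^\bG\mu(1)$ has the valuation of $s_3^{-1}$. At $t=0$ we have $\chi^\flat(1)/(|W|\mu(1))=s_0^{-1}$. Since $R_\bL^\bG\mu(1)$ has the valuation of $|G:L|\mu(1)$, we get $\df(\chi)=\df(\chi^\flat)$.
\end{proof}

\begin{cor}\label{cusp}
If $\mu\in\Irr(L)$ and $\df(\mu)=|\bS_\bL^F|_3$, then $\mu$ is cuspidal.
\end{cor}

\begin{proof}
Take a minimal split Levi subgroup $\bL'\le\bL$ with ${}^*\sR^\bL_{\bL'}\mu\ne0$. By transitivity, Theorem \ref{deform} applies to $\mu$ with $(\bL,\bL')$ in place of $(\bG,\bL)$. As $\bS_{\bL'}^F$ is an abelian normal subgroup of $N_L(\bL')$, It\^o's theorem gives $\df(\mu)=\df(\mu^\flat)\ge|\bS_{\bL'}^F|_3$. Hence $\bS_{\bL'}=\bS_\bL$ and $\bL'=\bL$.
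\end{proof}

\subsection{The action of automorphisms}

From now on $\bG$ is simple and simply connected, $G$ is quasi-simple, and $A=G\rtimes\Aut(G)$. Let $\Gamma$ be the group of abstract automorphisms of $\bG$ generated by the bijective endomorphisms commuting with $F$. Then $\Gamma/\langle F\rangle=\Aut(G)$ by \cite[\S2.5]{GLS98}. The group $\tilde A=G\rtimes\Gamma$ acts on $\bG$, with $G$ acting by conjugation. Let $\tilde N$ be the stabilizer of $\bL$ in $\tilde A$, and $\hat N=\tilde N/\langle F\rangle\le A$.

Each $n\in\tilde N$ transports $\sH(c)$ to $\sH(nc)$, compatibly with the operators $\theta$. So the group of pairs $(\gamma,n)$, with $n\in\tilde N$ and $\gamma$ a path from $nc$ to $c$, acts on $\sH$. Consider the pair $(\delta,F)$, where $\delta$ is the path given by a minimal gallery from $\eps c$ to $c$. It acts trivially, since $F$ acts by the inverse of the pull-back. It is central by the relations of Lemma \ref{theta}. Dividing by it, we obtain an extension
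$$1\to\Pi\to\hat\cB\to\hat N\to1,\qquad\phi\mapsto\bar\phi,$$
with $\cB\unlhd\hat\cB$. If $\cP$ is associated with $(A_\chi,G,\chi)$, then
$$\cQ(\phi)=\phi\otimes\cP(\bar\phi)$$
is a projective representation of $\hat\cB_\chi$ on $M_\chi=(\sH\otimes V_\chi)^G$. It has the factor set of $\cP$, and it extends the action of $\cB$ defined in \S\ref{DL}.

\begin{prop}\label{equiv}
The bijection $\flat$ is $\hat N$-equivariant. For $\chi\in\cE_\bL$ we have
$$(A_\chi,G,\chi)\ge_c(\hat N_\chi,N,\chi^\flat)$$
by means of projective representations $\cP,\cP'$ such that $\tr\cQ(\phi)\equiv\tr\cP'(\bar\phi)$ for all $\phi\in\hat\cB_\chi$.
\end{prop}

\begin{proof}
Proposition \ref{mackey} gives $A_\chi=G\hat N_\chi$. The group $\hat\cB$ fixes $e$ and permutes the pairs $(\pi,\sigma L)$. By the uniqueness in Lemma \ref{quad} it permutes the relations \eqref{rel}. So it acts on $\cH$, which proves equivariance.

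The group $\hat\cB_\chi$ acts by inner automorphisms on the matrix factor of $\cH$ belonging to $\chi$. Hence the representation of $\cB$ given by this factor extends to a projective representation $\cQ_t$ of $\hat\cB_\chi$ over $\cR$, with factor set inflated from $\hat N_\chi/N$. As $\cR^\times$ is divisible, we may assume that the values of this factor set are roots of unity. By Schur's lemma we can then normalize $\cP$ so that the specialization $\cQ_3$ is $\cQ$. The specialization $\cQ_0$ is trivial on $\Pi$. It therefore defines a projective representation $\cP'$ of $\hat N_\chi$ associated with $\chi^\flat$, with the same factor set as $\cP$.

An element of $C_A(G)$ has the form $x^{-1}\mathrm{ad}(x)$ with $x\in G$. It lifts to an element of finite order in $\hat\cB$ which centralizes $\cB$ and acts trivially on $\sH$. Its image under $\cQ_t$ is a scalar root of unity, so $\cP$ and $\cP'$ give the same scalar.

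Finally, some power of $\cQ_t(\phi)$ is the image of an element of $\Pi$, and this is integral over $\cR_0$ by \eqref{HL}. Thus $\tr\cQ_t(\phi)\in\cR_0$, and its two specializations are congruent.
\end{proof}

\subsection{The blocks}

In this subsection we put $Z=Z(\bL)^F_3$ and assume that
\begin{equation}\label{cent}
C^\circ_\bG(Z)=\bL\ne\bG.
\end{equation}
Then $C_{\bU_c}(Z)=1$ and $N_A(Z)=\hat N$. Also $C_G(Z)=L$ by \eqref{mink}.

\begin{lem}\label{cong}
Let $\chi\in\Irr(G)$ and $n\in C_{A_\chi}(Z)$. Then $n$ has a lift $\phi\in\hat\cB$ such that
$$\str\cQ(\phi l)\equiv\tr\cP(nl)\quad\text{for all }l\in L.$$
\end{lem}

\begin{proof}
If $\eps=1$, we lift $n$ by a minimal gallery. Then $M_\chi=e_cV_\chi$ and
$$\tr\cQ(\phi l)=|\bU_c^F|^{-1}\sum_{u\in\bU_c^F}\tr\cP(unl).$$
The summand is constant on the orbits of $Z$ acting by conjugation, and the only fixed point is $u=1$. This proves the congruence.

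Let $\eps=-1$ and let $\tilde n\in\tilde N$ lift $n$. It acts on $X_*(\bS)\otimes\Z_3$ by a matrix congruent to $1$ modulo $3$, and some power of this matrix is scalar. Taking logarithms, we see that the matrix is itself scalar. After multiplying $\tilde n$ by a power of $F$, we may thus assume that $\tilde n^{-1}$ is a Frobenius endomorphism stabilizing $\bU_c$. Put $\phi=(1,\tilde n)$. Since $\tilde nl$ has the same properties as $\tilde n$, we may take $l=1$. By the Lefschetz formula,
$$\str\cQ(\phi)=\frac1{|G|}\sum_{x\in G}|\{g\in\bY_c\mid g=x\,\tilde n(g)\}|\,\tr\cP(xn)=\sum_u\tr\cP\big(g_u\tilde n(g_u)^{-1}n\big).$$
Here $u$ runs over the fixed points of $\tilde n$ in $\bU_c$, and $g_u^{-1}F(g_u)=u$. For $z\in Z$ we may take $g_{z^{-1}uz}=g_uz$. So again the summand is constant on $Z$-orbits, and only $u=1$ contributes modulo $3$.
\end{proof}

\begin{thm}\label{key}
Assume \eqref{cent}. Let $f$ be a block of $L$ with defect group $Z$ all of whose irreducible characters are cuspidal. Put $b_N=f^N$ and $b=f^G$, and let $D$ be a defect group of $b_N$. Then $D$ is a defect group of $b$, and $A_b=G\hat N_{b_N}$. The map $\flat$ restricts to an $\hat N_{b_N}$-equivariant bijection $\Irr_0(b)\to\Irr_0(b_N)$ such that
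$$(A_\chi,G,\chi)\ge_b(\hat N_\chi,N,\chi^\flat)\quad\text{for all }\chi\in\Irr_0(b).$$
\end{thm}

\begin{proof}
As $C_N(Z)=L$, the block $b_N$ is the sum of the $N$-conjugates of $f$. Thus $D\cap L=Z$ and $|D:Z|=|N_f:L|_3$. Let $i$ be a primitive idempotent of $\cO Lf$. Since $f$ has central defect, all $\mu\in\Irr(f)$ have the same degree $m$, with $m_3=|L:Z|_3$, and they satisfy $\mu(i)=1$. For any character $\eta$ of $N$ we therefore have
\begin{equation}\label{deg}
\eta(b_N)=|N:N_f|\,m\,\eta(i).
\end{equation}
In particular, $\psi\in\Irr(b_N)$ has height zero if and only if $\psi(i)\not\equiv0$.

Let $\psi=\chi^\flat\in\Irr_0(b_N)$. By Corollary \ref{end-alg}, Proposition \ref{equiv} and Lemma \ref{cong}, there is a sign $\varepsilon_\chi$ such that $\tr\cP(n)\equiv\varepsilon_\chi\tr\cP'(n)$ for all $n\in C:=C_{A_\chi}(Z)$. Let $u\in\cO A_\chi$ be homogeneous, and put $H=\hat N_\chi$. Since $Z$ centralizes $i$, the non-trivial $Z$-orbits in the support of $u$ contribute multiples of $3$ to the following traces. So
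$$\omega_\cP(u)\chi(i)=\tr\cP(iu)\equiv\tr\cP(iu_C)\equiv\varepsilon_\chi\tr\cP'(iu_C)\equiv\varepsilon_\chi\tr\cP'(iu_H)=\varepsilon_\chi\omega_{\cP'}(u_H)\psi(i).$$
For $u=1$ this gives $\chi(i)\equiv\varepsilon_\chi\psi(i)\not\equiv0$. Cancelling, we obtain \eqref{B}. Hence $\chi\in\Irr(b)$ and the relation $\ge_b$ holds.

Consider the central element $z=\Tr_N^G(b_N)$. For $\chi'\in\Irr(b)$ we have $\omega_{\chi'}(z)=|G:N|\chi'(b_N)/\chi'(1)$. By \eqref{deg}, this has the same valuation as
\begin{equation}\label{val}
\chi'(i)\df(\chi')/|D|.
\end{equation}
For $\chi'=\chi$ this is a unit, because $\df(\chi)=\df(\psi)=|D|$. So it is a unit for all $\chi'\in\Irr(b)$. As $\chi'(i)$ is an integer, we get $\df(\chi')\le|D|$, and $D$ is a defect group of $b$.

Conversely, let $\chi'\in\Irr_0(b)$. Then $\chi'(i)\not\equiv0$ by \eqref{val}, and Lemma \ref{cong} with $n=1$ shows that $iM_{\chi'}\ne0$. So $\chi'\in\cE_\bL$, and $\chi'^\flat$ lies in $\Irr_0(b_N)$. This proves bijectivity. Finally, if $a\in A_b$, then ${}^a\chi$ has height zero in $b$. By Proposition \ref{mackey}, the pairs ${}^a(\bL,f)$ and $(\bL,f)$ are then $G$-conjugate, so $A_b=G\hat N_{b_N}$.
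\end{proof}

\section{The quasi-isolated blocks}\label{qi}

In this section $b$ is a strictly quasi-isolated block of $G$ of non-central defect. We take $s$, $\bL$, $\lambda$ and $\bC$ as in Theorem \ref{KM}, and put
$$f=\bl(\lambda),\qquad Z=Z(\bL)^F_3,\qquad\Lambda=X_*(\bS)\otimes\Z_3.$$
As usual, $\SL_n(-q)$ and $E_6(-q)$ denote the twisted groups.

\subsection{The cuspidal pair}

\begin{prop}\label{pair}
The pair $(\bL,f)$ satisfies the hypotheses of Theorem \ref{key}, and $b=f^G$. If $G={}^3D_4(q)$, then $\bL$ is a torus. Otherwise $Z=\bS^F_3$, and $Z$ maps isomorphically onto the Sylow $3$-subgroup of $L/[\bL,\bL]^F$.
\end{prop}

\begin{proof}
Let $\bH=C^\circ_{\bG^*}(s)$, let $A(s)=C_{\bG^*}(s)/\bH$, which is a $3'$-group, and let $o$ be the order of $s$. We use the classification of quasi-isolated elements \cite{Bo05}. Outside type $A$ we have $o\in\{1,2,4,5\}$. In type $A$, the eigenvalues of a lift of $s$ form a coset of the group of $o$-th roots of unity, and $A(s)$ permutes them regularly. As $s$ is strictly quasi-isolated, $A(s)^F$ is transitive on them. So $F$ fixes $A(s)$, whence $q^2\equiv1\pmod o$, and $F$ permutes the eigenvalues in cycles of equal length $r\mid o$. In all types $q^4\equiv1\pmod o$.

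If $G={}^3D_4(q)$, then $s=1$ or $\bH$ has type $A_1^4$. As $b$ has positive defect, $\bL$ is the maximal torus centralizing a Sylow $d$-torus. So $f$ has defect group $Z$, and its characters are cuspidal.

Let $G\ne{}^3D_4(q)$. We apply \S\ref{lie} to the split Levi subgroup $\bC$ of $\bH$. This gives a maximal torus of $\bC$ on which $F=\eps q\varphi$, where $\varphi$ stabilizes a basis of the root system of $\bH$. Now $\varphi^4$ lies in the Weyl group of $\bG^*$ and fixes $s$, so it lies in a subgroup isomorphic to $A(s)$. Thus $\varphi$ has order prime to $3$, and $|Z^\circ(\bC)^F|_3=|\bS^F|_3$ by Theorem \ref{KM}(ii).

Components of type $A_k((\eps q)^j)$ with $k\geq1$ have no $d$-cuspidal unipotent characters. Those of type $E_6(\eps q)$ have none of central defect. So $Z([\bC,\bC])^F$ is a $3'$-group, and Theorem \ref{KM}(iii) with the degree formula gives $\df(\lambda)=|\bS^F|_3$. Since $s$ is a $3'$-element, $\lambda$ is trivial on $Z$. Hence $Z=\bS^F_3$ and $f$ has defect group $Z$. Its characters are cuspidal by Corollary \ref{cusp}. As $b$ has non-central defect, $\bL\ne\bG$.

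No linear character of order $3$ of $L/[\bL,\bL]^F$ fixes $\lambda$, again because $s$ is a $3'$-element. So the constituents of the restriction of $\lambda$ to $[\bL,\bL]^F$ have defect zero. It follows that $Z\cap[\bL,\bL]=1$. Comparing orders gives the last assertion of the proposition.

For \eqref{cent} we must see that no root outside $\bL$ is trivial on $Z$. If $G=\SL_n(\eps q)$, then $\bC$ is a torus, $\bL=(\GL_r)^k\cap\SL_n$, and $\Lambda$ is the root lattice of type $A_{k-1}$. For the other classical groups, $\Lambda$ has a basis on which $W$ acts by signed permutations, and the restricted roots have the form $\pm x_i\pm x_j$, $\pm x_i$ or $\pm2x_i$. In both cases no restricted root is divisible by $3$ on $\Lambda$. For the exceptional groups, including ${}^3D_4(q)$, the equality $C^\circ_\bG(Z)=\bL$ for these pairs is part of the determination of their blocks in \cite{En00} for $s=1$ and in \cite[\S\S3--6]{KM13} for $s\ne1$.

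Finally, $N_f/Z$ has a block covering $\lambda$ whose defect groups have order $|N_f:L|_3$. So some $\chi^\flat\in\Irr_0(f^N)$ lies over $\lambda$. Then $\chi\in\Irr(f^G)$ by Theorem \ref{key}. By Corollary \ref{end-alg}, $\chi$ is a constituent of $R_\bL^\bG(\lambda)$. Hence $f^G=b$.
\end{proof}

\subsection{Normalizers of defect groups}

Let $D$ be a defect group of $b_N=f^N$, and hence of $b$.

\begin{lem}\label{char}
Assume that $G\ne G_2(q)$ and that $Z$ is not characteristic in $D$. Then $\dim\bS=2$, $D$ is extraspecial of order $27$ with $Z(D)\le Z(\bG)$, and
$$C_\bG(D)=Z(D)\times\bM,$$
where $\bM$ is $\SL_r$ with $3\nmid r$, or $G_2$, or $\mathrm{PGL}_3$, and $Z(\bM)\le Z(\bG)$.
\end{lem}

\begin{proof}
Suppose that $G={}^3D_4(q)$. Then $|D:Z|=3$ and $|D|\ge81$. The centre of $D$ is the $3$-part of a torus of order $q^2+\eps q+1$, so it has order $3$. Hence $Z$ is the only abelian maximal subgroup of $D$, a contradiction.

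Thus $Z\cong\Lambda/3^a\Lambda$, where $3^a=(q-\eps)_3$. Let $Z'\ne Z$ be the image of $Z$ under an automorphism of $D$, and put $Q=Z'Z/Z\le W$. Then $[Z,Q,Q]=1$ and $|Z:C_Z(Q)|\le|Q|$. For $1\ne w\in Q$ we have $(w-1)^2\equiv0\pmod{3^a}$, so $w^3=1$ by \eqref{mink}. If $\zeta$ is a primitive cube root of unity, then $(w-1)^2$ has the eigenvalue $-3\zeta$. Hence $a=1$, and the idempotent $(1+w+w^2)/3$ preserves $\Lambda$.

Therefore $\Lambda=\Lambda^Q\oplus\Lambda_1\oplus\dots\oplus\Lambda_j$, where $Q$ acts on $\Lambda_i\cong\Z_3[\zeta]^{n_i}$ through a non-trivial character. We get
$$3^{n_1+\dots+n_j}=|Z:C_Z(Q)|\le|Q|\le3^j.$$
So all $n_i$ are $1$, and some $w\in Q$ acts non-trivially on $\Lambda_1$ only. This element moves a plane in $\mathfrak a$, and it induces a transvection on $\Lambda/3\Lambda$. A signed permutation of order $3$ does not do so. This excludes the classical groups other than $\SL_n(\eps q)$.

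Let $G$ be $F_4(q)$, $E_6(-\eps q)$, $E_7(q)$ or $E_8(q)$. With $\bT$ and $\varphi$ as in \S\ref{lie}, the lattice $(X_*(\bT)\otimes\Z_3)^\varphi$ is self-dual for the invariant form. The orthogonal complement of $\Lambda$ in it consists of cocharacters of $[\bL,\bL]$. As $Z\cap[\bL,\bL]=1$, the form is non-degenerate on $\Lambda/3\Lambda$. But orthogonal groups in characteristic $3$ contain no transvections.

A $3$-cycle does not act quadratically modulo $3$ on the root lattice $A_{k-1}$ if $k\ge4$. So for $G=\SL_n(\eps q)$ we have $k=3$ and $n=3r$. Then $D$ is extraspecial of order $27$, and its centre consists of scalars. The natural module is a sum of $r$ copies of an irreducible $D$-module. This gives $C_\bG(D)=Z(D)\times\SL_r$.

Let $G=E_6(\eps q)$. Here $s=1$ or $\bH$ has type $A_5A_1$, so either $\bL$ is a maximal torus or $[\bL,\bL]=\mathrm{Spin}_8$. In the first case $w$ would be a $3$-cycle in a parabolic subgroup of type $A_3$, which has just been excluded. In the second case $\bS=Z^\circ(\bL)$ has dimension $2$, the group $D$ is extraspecial with centre $Z(\bG)$, and $C_\bG(Z)=\bL$. An element of $D\setminus Z$ induces a graph automorphism of order $3$ on $\mathrm{Spin}_8$. Its fixed group $\bM$ is $G_2$ or $\mathrm{PGL}_3$ \cite[\S4.7]{GLS98}. Since $\bS\cap[\bL,\bL]$ is a $2$-group, $C_\bG(D)=Z(D)\times\bM$.
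\end{proof}

\begin{lem}\label{norm}
Assume that $G\ne G_2(q)$ and $N_G(D)\not\le N$. Then, with $M=\bM^F$,
$$N_G(D)=E\times M\quad\text{and}\quad N_N(D)=E_0\times M,$$
where $E=D\rtimes Q_8$ with $Q_8$ acting faithfully on $D/Z(D)$, and $E_0=D\rtimes Z(Q_8)$. Both $E$ and $M$ are normal in $N_A(D)$, and $C_A(D)$ centralizes $E$.
\end{lem}

\begin{proof}
Since $N=N_G(Z)$, Lemma \ref{char} applies. The group $N_\bG(D)/DC_\bG(D)$ embeds in $\SL(D/Z(D))=\SL_2(3)$. Let $w\in D\setminus Z$ and choose $y\in\bS$ with $[y,w]\in Z\setminus Z(D)$. Then $y$ induces a transvection fixing the line $Z/Z(D)$. As $N_G(D)$ moves this line, the embedding is onto.

Now $\SL_2(3)$ has no subgroup of index $2$, so $N_\bG(D)$ induces inner automorphisms on $\bM$. Thus $N_\bG(D)=E_1\bM$, where $E_1$ is the centralizer of $\bM$ in $N_\bG(D)$. The group $E_1/D$ is a central extension of $\SL_2(3)$ by the $3'$-group $Z(\bM)$, so it splits. Hence $E=[E_1,E_1]$ is $D\rtimes Q_8$, and $E\times\bM$ has index $3$ in $N_\bG(D)$. Both factors are canonically determined by $D$.

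An automorphism of $E$ which is trivial on $D$ is given by a homomorphism $E\to Z(D)$, so it is trivial. Therefore $F$ and $C_A(D)$ centralize $E$. If $N_G(D)\ne E\times M$, then some $l\in G$ acts on $D$ as $y$ does. So $l\in L$ and $[l,w]\in Z\setminus Z(D)$. Projecting to the Sylow $3$-subgroup of $L/[\bL,\bL]^F$, which is isomorphic to $Z$, gives $[l,w]\in[Z,w]=Z(D)$. This is a contradiction. Finally, the stabilizer of a line in $Q_8$ is $Z(Q_8)$.
\end{proof}

\subsection{The inductive condition}

\begin{thm}\label{qithm}
Assume that all non-abelian simple groups of order less than $|G/Z(G)|$ satisfy the (iAM) condition. Then every block of $G$ is AM-good.
\end{thm}

\begin{proof}
By Theorem \ref{Ru} it suffices to treat $b$ as above. If $G=G_2(q)$, then $\bL$ is a torus, and either $D=Z$ or $D$ is a Sylow $3$-subgroup. In the latter case $D$ is an irreducible subgroup of $C_G(Z(D))=\SL_3(\eps q)$, so $C_G(D)=Z(D)$. Since $\Out(G)$ is cyclic, Proposition \ref{small}(i) applies. We exclude this case from now on.

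Let $b_0$ be the Brauer correspondent of $b_N$ in $N_N(D)$. Put $H_0=N_{\hat N}(D)_{b_N}$ and $H=N_A(D)_b$. Theorem \ref{key} and the Frattini argument give $A_b=GH_0$, so $H=N_G(D)H_0$. Theorem \ref{NS} applies to $N\unlhd\hat N$. Together with Theorem \ref{key} and Lemma \ref{cancel}, it yields an $H_0$-equivariant bijection $\Irr_0(b)\to\Irr_0(b_0)$ satisfying $\ge_b$. If $N_G(D)\le N$, we are done.

Otherwise we are in the situation of Lemma \ref{norm}. By Lemma \ref{cancel} it is enough to find an $H_0$-equivariant bijection $\Irr_0(b')\to\Irr_0(b_0)$ satisfying $\ge_b$, where $b'$ is the Brauer correspondent of $b$. The groups $E$ and $E_0$ have only one block each. So for some $H$-invariant $\vartheta\in\Irr(M)$ of defect zero,
$$\Irr_0(b')=\Irr(\bar E)\otimes\vartheta,\qquad\Irr_0(b_0)=\Irr(\bar E_0)\otimes\vartheta,$$
where $\bar E=E/Z(D)=3^2\rtimes Q_8$ and $\bar E_0=E_0/Z(D)=3^2\rtimes2$.

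The group $H=EH_0$ maps to $\Aut(\bar E)=3^2\rtimes\GL_2(3)$, and $H_0$ maps into $3^2\rtimes B$ for a Borel subgroup $B$. We have
$$(3^2\rtimes\GL_2(3))/\bar E\cong(3^2\rtimes B)/\bar E_0\cong\mathfrak S_3.$$
In $\Irr(\bar E)$, this group permutes the three non-trivial linear characters transitively. It fixes the remaining characters, of degrees $1$, $2$ and $8$. In $\Irr(\bar E_0)$ it fixes the two linear characters, and it has orbits of lengths $1$ and $3$ on the four characters of degree $2$. So there is an equivariant bijection $\xi\mapsto\xi_0$. The Sylow subgroups of $\mathfrak S_3$ are cyclic, so $\xi$ and $\xi_0$ extend to representations $\tilde\xi$ and $\tilde\xi_0$ of their stabilizers in $3^2\rtimes\GL_2(3)$ and $3^2\rtimes B$.

Let $\cP_\vartheta$ be a projective representation of $H/E\cong H_0/E_0$ associated with $\vartheta$. Then $\tilde\xi\otimes\cP_\vartheta$ and $\tilde\xi_0\otimes\cP_\vartheta$ have the same factor set. Both $\tilde\xi$ and $\tilde\xi_0$ are trivial on $C_H(D)$. This gives the condition on scalars and, by \eqref{trunc}, also \eqref{B}. So $\xi\otimes\vartheta\mapsto\xi_0\otimes\vartheta$ is the required bijection.
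\end{proof}

\section{The main theorems}\label{end}

\begin{proof}[Proof of Theorem \ref{main}]
We argue by induction on the order of the simple group $S$. Let $X$ be its universal covering group, and let $b$ be a block of $X$ with non-central defect group $D$. The alternating groups, the sporadic groups and the Suzuki and Ree groups are treated in \cite{Sp13}, \cite{Br} and \cite{Ma14}.

If $S$ is of Lie type in characteristic $3$, then $D$ is a Sylow subgroup \cite{Hu71}, and $C_{\Aut(X)}(D)$ is a $3$-group \cite[\S3.1]{GLS98}. So Proposition \ref{small}(i) applies. If $X=\bG^F$ as in \S\ref{qi}, then Theorem \ref{qithm} applies. In view of \cite[\S6.1]{GLS98} and the exceptional isomorphisms, there remain the Tits group and
$$L_3(4),\quad G_2(4),\quad S_6(2),\quad U_6(2),\quad O_8^+(2),\quad F_4(2),\quad{}^2E_6(2).$$
For these we use the notation and data of \cite{Atlas}. For the displayed groups $X/Z(X)_2=\bG^F$. By Theorem \ref{qithm} we may thus assume that $b$ covers a non-trivial character of $Z(X)_2$. Let $\bar D$ be the image of $D$ in $S$. Recall that it is a Sylow $3$-subgroup of the centralizer of some $3$-regular element $x\in S$.

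Let $S=L_3(4)$. Then $\Out(X)_b$ is contained in a Klein four group. The elements of order $3$ in $S$ have centralizers of order $9$, so $x=1$ and $C_S(\bar D)=\bar D$. Proposition \ref{small}(i) applies.

In the other cases $|Z(X)_3|\le3$ and $|\Out(X)_b|\le2$, and an outer involution inverts $Z(X)_3$. If $\bar D$ is abelian, Proposition \ref{small}(ii) applies. Assume that it is not. For the Tits group and $G_2(4)$, the Sylow $3$-subgroups have order $27$ and contain their centralizers, so Proposition \ref{small}(i) applies.

In the last five groups, every element $z$ of order $3$ has one of two properties: either $z\notin[C_S(z),C_S(z)]$, or the generalized Fitting subgroup of $C_S(z)$ is a $3$-group. Take $z$ of order $3$ in $[\bar D,\bar D]\cap Z(\bar D)$. It has the second property. As $\bar D$ comes from a defect group and $z\in Z(\bar D)$, we have $O_3(C_S(z))\le\bar D$. Hence $C_S(\bar D)\le\bar D$ and $x=1$. Once more Proposition \ref{small}(i) applies, and the proof is complete.
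\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
This follows from Theorems \ref{main} and \ref{NS}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{olsson}]
By K\"ulshammer \cite{Ku87}, the inequality for $B$ follows from Conjecture \ref{AM} for $B$ together with the $k(GV)$-theorem, whose proof was completed in \cite{GMRS04}.
\end{proof}

\end{document}
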